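\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mQ}{\mathcal{Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp GNS inequalities of fractional and higher order]{Best constants for Gagliardo-Nirenberg-Sobolev inequalities of fractional and higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gagliardo-Nirenberg-Sobolev inequality; sharp constants; fractional Laplacian; conformal geometry}
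\begin{abstract}
In every dimension $n\geq1$ and for every real order $0<s<\frac n2+1$, we compute the best constant and all extremal functions for the Gagliardo-Nirenberg-Sobolev inequality $\|w\|_q\leq C\|(-\Delta)^{s/2}w\|_2^\vartheta\|w\|_p^{1-\vartheta}$ with $p=\frac{2(n+1)}{n+2-2s}$ and $q=\frac{2(n+2)}{n+2-2s}$. This family joins an inequality of Del Pino and Dolbeault to the variational characterization of the Benjamin-Ono soliton. For negative $s$ it continues to a sharp inequality of Hardy-Littlewood-Sobolev type. Apart from the Sobolev and Del Pino-Dolbeault inequalities, these are the only Gagliardo-Nirenberg-Sobolev inequalities of this form which are extremized by a power of $1+|x|^2$. The proof combines a second variation argument on the sphere with a continuity argument in the order $s$.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Few inequalities of Sobolev type have a known best constant, and those which do usually owe it to geometry. The model case is the Sobolev inequality
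\begin{equation}
\label{eqn:sobolev}
\|w\|_{\frac{2n}{n-2s}}\leq C\|(-\Delta)^{s/2}w\|_2,\qquad 0<s<\frac n2,
\end{equation}
on $\bR^n$. Its best constant was found by Aubin~\cite{Aubin} and Talenti~\cite{Talenti} for $s=1$, and by Lieb~\cite{Lieb} for all $s$; see also Beckner~\cite{Beckner}. The inequality is conformally invariant, and its extremal functions are powers of the conformal factor of the round metric. Frank and Lieb~\cite{FrankLieb} later showed that they can be identified using only conformal invariance and the second variation.

The Gagliardo-Nirenberg-Sobolev (GNS) inequalities
\begin{equation}
\label{eqn:gns}
\|w\|_q\leq C\|(-\Delta)^{s/2}w\|_2^\vartheta\,\|w\|_p^{1-\vartheta},
\end{equation}
where $1\leq p<q<\infty$ and $\vartheta\in(0,1)$ is fixed by scaling, are not invariant under inversions, and much less is known about them. For $s=1$, best constants were computed by Sz.-Nagy~\cite{Nagy} in dimension one, by Carlen and Loss~\cite{CarlenLoss} for the Nash inequality, and by Del Pino and Dolbeault~\cite{DD} for the two families $q=2(p-1)$ and $p=2(q-1)$. In these families the extremal functions are powers of $1+|x|^2$ and of $(1-|x|^2)_+$, respectively. Case~\cite{Case1} explained their special role by realizing the GNS constants as conformal invariants of smooth metric measure spaces. His weighted Yamabe problem~\cite{Case2} grew out of this description; for recent work in the curved setting, see also~\cite{CMR}.

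Conformal geometry treats all orders $s$ in~\eqref{eqn:sobolev} alike. If it also accounts for the inequalities of Del Pino and Dolbeault, then these should have relatives of other orders. Extremal functions for~\eqref{eqn:gns} are known to exist in great generality~\cite{BFV}, they are unique up to symmetries when $p=2$ and $0<s<1$~\cite{FL,FLS}, and there are bounds for the constants~\cite{MP}. However, for noninteger $s$, the only explicit extremal function we know of in the literature is the Benjamin-Ono soliton $(1+x^2)^{-1}$. It corresponds to $(n,s,p,q)=(1,\frac12,2,3)$ and is identified by the uniqueness theorem of Amick and Toland~\cite{AT}. The usual proofs of the Del Pino-Dolbeault inequalities use ordinary differential equations or the chain rule for the gradient (cf.\ \cite{CNV,DD}), and neither is available for a nonlocal energy. When $s>1$, symmetric decreasing rearrangement is lost as well.

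Our main result gives a sharp GNS inequality in every dimension and for every order $0<s<\frac n2+1$. All functions in this article are real-valued, and $|S^n|$ is the volume of the unit $n$-sphere.

\begin{thm}
\label{thm:main}
Let $n\geq1$ and $0<s<\frac n2+1$. Set
\[ p=\frac{2(n+1)}{n+2-2s},\qquad q=\frac{2(n+2)}{n+2-2s}, \]
\[ \Lambda_s=\frac{n(n+2-2s)}{2(n+2)}\,\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2+1-s)}\left(\frac{n+1}{n+2}\,|S^n|\right)^{\frac{2s}{n}} . \]
Then every $w\in L^p(\bR^n)$ with $(-\Delta)^{s/2}w\in L^2(\bR^n)$ satisfies
\begin{equation}
\label{eqn:main}
\Lambda_s\left(\int_{\bR^n}|w|^q\right)^{\frac{n+2s}{n}}\leq\left(\int_{\bR^n}|(-\Delta)^{s/2}w|^2\right)\left(\int_{\bR^n}|w|^p\right)^{\frac{4s}{n}} .
\end{equation}
Equality holds if and only if, for some $c\in\bR$, $\lambda>0$ and $x_0\in\bR^n$,
\begin{equation}
\label{eqn:extremal}
w(x)=c\left(\lambda^2+|x-x_0|^2\right)^{-\frac{n+2-2s}{2}} .
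\end{equation}
\end{thm}

For $s=1$ this is the Del Pino-Dolbeault inequality whose dimensional parameter, in the sense of~\cite{Case1}, is $m=2$. For $n=1$ and $s=\frac12$ it is the Benjamin-Ono inequality. Neither result is used in the proof. For $s=\frac12$ we have $p=2$ in all dimensions, and the theorem says that the ground state of
\[ \sqrt{-\Delta}\,w+w=w^{\frac{n+3}{n+1}} \]
is a multiple of the Poisson kernel. This gives a sharp bound on the lowest eigenvalue of $\sqrt{-\Delta}-V$; see Corollary~\ref{cor:keller}. For $0<s<1$, a power of~\eqref{eqn:extremal} was found by Huang~\cite{Huang} as a self-similar profile of the fractional porous medium equation.

The family continues to negative orders. There $\int w(-\Delta)^sw$ is a positive multiple of $\iint w(x)w(y)|x-y|^{-n-2s}$, and the result is a sharp inequality of Hardy-Littlewood-Sobolev type.

\begin{thm}
\label{thm:hls}
Let $n\geq1$ and $-\frac n2<s<0$, and define $p$, $q$ and $\Lambda_s$ by the formul\ae\ of Theorem~\ref{thm:main}. Then every $w\in L^p(\bR^n)\cap L^q(\bR^n)$ satisfies
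\[ \int_{\bR^n}w\,(-\Delta)^sw\leq\Lambda_s\left(\int_{\bR^n}|w|^p\right)^{-\frac{4s}{n}}\left(\int_{\bR^n}|w|^q\right)^{\frac{n+2s}{n}}, \]
with equality if and only if $w$ has the form~\eqref{eqn:extremal}.
\end{thm}

Theorem~\ref{thm:main} completes the list of inequalities~\eqref{eqn:gns} whose extremal functions come from the round metric.

\begin{thm}
\label{thm:only}
Let $s>0$ and suppose that $(1+|x|^2)^{-\alpha}$ is an extremal function for~\eqref{eqn:gns} for some $\alpha>0$. Then either $s=1$ and $q=2(p-1)$, or $s$, $p$ and $q$ are as in Theorem~\ref{thm:main}.
\end{thm}

The proof of Theorem~\ref{thm:main} has two parts. The first adapts the method of Frank and Lieb~\cite{FrankLieb}, who normalize a center of mass on the sphere as in Hersch's work~\cite{Hersch} and then test the second variation with the coordinate functions. We place the center of mass of $|w|^p\,dx$ at distance $\frac1{n+1}$ from the origin. The second variation then gives a sharp \emph{upper} bound for the energy of an extremal function. For Theorem~\ref{thm:hls} this is enough. For Theorem~\ref{thm:main} the bound points in the wrong direction, but its equality case shows that no other minimizer can tie with~\eqref{eqn:extremal}.

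The second part exploits this by varying the order. When $s\leq\frac12$, H\"older's inequality gives a matching lower bound for the energy. As $s$ increases, the function~\eqref{eqn:extremal} could stop being a minimizer only through a tie, or through the appearance of new minimizers close to it. We exclude the second possibility with a spectral gap.

The sections are arranged in the following way.

In Section~\ref{sec:bg}, we introduce the energy space and transfer the problem to the sphere.

In Section~\ref{sec:lemma}, we prove a commutator formula and normalize the center of mass.

In Section~\ref{sec:functional}, we study the GNS functional of order $s$. We show that its extremal value is attained and, for $s>0$, continuous in $s$, and we compute the second variation.

In Section~\ref{sec:proof}, we prove Theorem~\ref{thm:main} and Theorem~\ref{thm:hls}.

In Section~\ref{sec:conclusion}, we prove Theorem~\ref{thm:only} and describe a fractional relative of the second Del Pino-Dolbeault family.

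\section{Background}
\label{sec:bg}

Until the end of Section~\ref{sec:proof}, we assume that $-\frac n2<s<\frac n2+1$ and $s\neq0$, and we write
\[ a=\frac n2+1-s,\qquad b=\frac n2+s,\qquad p=\frac{n+1}{a},\qquad q=\frac{n+2}{a},\qquad\theta=\frac{2s}{n} . \]
Thus $a$, $b$ and $1+\theta$ are positive, $1<p<q$, and
\begin{equation}
\label{eqn:algebra}
\begin{gathered}
a+b=n+1,\qquad b-a+1=2s,\qquad(1+\theta)q=2+2\theta p,\\
p-1=\frac ba,\qquad p-2=\frac{2s-1}{a},\qquad q-2=\frac{2s}{a} .
\end{gathered}
\end{equation}

\subsection{The Energy Space}

Let $\hat w$ be the unitary Fourier transform of $w$ and set
\[ E_s(w)=\int_{\bR^n\setminus\{0\}}|\xi|^{2s}|\hat w(\xi)|^2\,d\xi . \]

\begin{defn}
If $s>0$, the \emph{energy space} $\mD_s$ consists of those $w\in L^p(\bR^n)$ for which $\hat w$ is a function away from the origin and $E_s(w)<\infty$. It is a Banach space with norm $\|w\|_p+E_s(w)^{1/2}$. If $s<0$, we set $\mD_s=L^p(\bR^n)\cap L^q(\bR^n)$.
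\end{defn}

If $s<0$, then $p<\frac{2n}{n-2s}<q$. The Hardy-Littlewood-Sobolev inequality says that $E_s$ is continuous on $L^{2n/(n-2s)}$, so it is continuous on $\mD_s$. For $s>0$ we need the following standard facts. We include the proof, which follows Chemin and Xu~\cite{CheminXu}, to show the uniformity in $s$.

\begin{lem}
\label{lem:rough}
Let $s>0$ and $r=2+\frac{2sp}{n}$. Then $r>q$, and
\begin{equation}
\label{eqn:rough}
\int_{\bR^n}|w|^r\leq CE_s(w)\|w\|_p^{r-2}
\end{equation}
for all $w\in\mD_s$, with $C$ locally bounded in $s$. Moreover, $C_c^\infty(\bR^n)$ is dense in $\mD_s$.
\end{lem}

\begin{proof}
We have $q=2+\frac{2sp}{n+1}<r$. Fix an even function $\chi\in C_c^\infty(\bR^n)$ with $0\leq\chi\leq1$ and $\chi=1$ on the unit ball, and let $S_R$ be the Fourier multiplier with symbol $\chi(\xi/R)$. Suppose that $\|w\|_p=1$. There is a constant $C_0$ depending only on $\chi$ such that
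\begin{equation}
\label{eqn:split}
\|S_Rw\|_\infty+R^{-1}\|\nabla S_Rw\|_\infty\leq C_0R^{n/p},\qquad\|w-S_Rw\|_2^2\leq\int_{|\xi|>R}|\hat w|^2 .
\end{equation}
Given $t>0$, choose $R$ with $2C_0R^{n/p}=t$. Then $|\{|w|>t\}|\leq4t^{-2}\int_{|\xi|>R}|\hat w|^2$, and hence
\[ \int|w|^r\leq4r\int|\hat w(\xi)|^2\int_0^{2C_0|\xi|^{n/p}}t^{r-3}\,dt\,d\xi=\frac{4r(2C_0)^{r-2}}{r-2}E_s(w) . \]

Since $1<p<\infty$, the functions $(S_R-S_{1/R})w$ converge to $w$ in $\mD_s$ as $R\to\infty$. They belong to $L^p\cap H^k$ for every $k$, so multiplying them by cutoff functions proves the density.
\end{proof}

\subsection{Passing to the Sphere}

We identify $\bR^n$ with the punctured sphere by
\[ x\mapsto\omega=(\omega_1,\dotsc,\omega_{n+1})=\frac{(2x,1-|x|^2)}{1+|x|^2}, \]
and denote the conformal factor by
\[ v=1+\omega_{n+1}=\frac{2}{1+|x|^2} . \]
Integrals and norms on $S^n$ are taken with respect to the uniform probability measure $d\omega$. Thus $dx=|S^n|v^{-n}d\omega$, $\int v\,d\omega=1$, and $\int v^2d\omega=\frac{n+2}{n+1}$.

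Let $\mH_l$ be the space of spherical harmonics of degree $l$, and write $\phi_l$ for the component of $\phi$ in $\mH_l$. Define
\[ \mE(\phi)=\sum_{l\geq0}\mu_l\|\phi_l\|_2^2,\qquad\mu_l=\frac{\Gamma(a)}{\Gamma(b)}\,\frac{\Gamma(l+b)}{\Gamma(l+a-1)} . \]
In particular,
\[ \mu_0=a-1,\qquad\mu_1=b,\qquad\mu_2=\frac{b(b+1)}{a} . \]
For $l\geq1$ the numbers $\mu_l$ are positive and comparable to $l^{2s}$, locally uniformly in $s$. They increase with $l$ when $s>0$. Note that $\mu_0\leq0$ when $s\geq\frac n2$.

\begin{prop}
\label{prop:sphere}
Let $w\in\mD_s$ and write $w=v^au$. Then $vu\in H^s(S^n)$ and
\begin{equation}
\label{eqn:transfer}
\begin{gathered}
E_s(w)=|S^n|\frac{\Gamma(b)}{\Gamma(a)}\mE(vu),\\
\int_{\bR^n}|w|^p=|S^n|\int|u|^pv\,d\omega,\qquad\int_{\bR^n}|w|^q=|S^n|\int|u|^qv^2\,d\omega .
\end{gathered}
\end{equation}
Moreover, $\omega_jw\in\mD_s$ for $1\leq j\leq n+1$, and $v^a\in\mD_s$.
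\end{prop}

\begin{proof}
The last two identities follow from $ap=n+1$ and $aq=n+2$. For $s<0$, the first is the classical diagonalization of the Riesz potential by stereographic projection and the Funk-Hecke formula~\cite{Beckner,FrankLieb}, and the other claims are clear.

For fixed $w\in C_c^\infty(\bR^n)$, the function $vu=v^{s-n/2}w$ is entire in $s$ with values in $C^\infty(S^n)$. If we read $\|\phi_l\|_2^2$ as $\int\phi_l^2\,d\omega$, both sides of the first identity are holomorphic for $\operatorname{Re}s>-\frac n2$. Hence it also holds for $s>0$.

Now let $s>0$, and let $w_k\in C_c^\infty(\bR^n)$ converge to $w$ in $\mD_s$. By Lemma~\ref{lem:rough}, $w_k\to w$ in $L^q$. Since $q>2$, H\"older's inequality for the measure $v^2d\omega$ gives $vu_k\to vu$ in $L^2(S^n)$. The first identity, applied to differences, then shows that $vu_k\to vu$ in $H^s(S^n)$, and so the identity holds for $w$. Multiplication by $\omega_j$ is bounded on $H^s(S^n)$, so $\omega_jw_k$ is a Cauchy sequence in $\mD_s$ and $\omega_jw\in\mD_s$.

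Finally, decompose $v^a$ with a dyadic partition of unity. By scaling, the piece supported where $|x|\sim2^k$ has norm $O(2^{-2ak}(2^{kn/p}+2^{k(a-1)}))$ in $\mD_s$. This is summable because $n/p<a$.
\end{proof}

From now on, $u$ always denotes $v^{-a}w$, so that the expected extremal function is $u=1$. Denoting the polarization of $\mE$ by the same letter, we have
\begin{equation}
\label{eqn:Ev}
\mE(v,\phi)=\int(bv-2s)\phi\,d\omega,\qquad\mE(v)=a-1+\frac{b}{n+1}=\frac{na}{n+1} .
\end{equation}

\begin{remark}
The measures $v^2d\omega$ and $v\,d\omega$ in~\eqref{eqn:transfer} are the ones which appear in Case's conformal GNS functional~\cite{Case1} with $m=2$ and $k=1$. The choice $m=2$ is special for all orders at once because the energy is then evaluated on $vu$, and $v$ involves only spherical harmonics of degrees zero and one.
\end{remark}

\section{Two Useful Lemmas on the Sphere}
\label{sec:lemma}

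The first lemma is the commutator formula behind the method of Frank and Lieb (cf.\ \cite{Case3,FrankLieb}).

\begin{lem}
\label{lem:commutator}
For every $\phi\in H^s(S^n)$,
\[ \sum_{j=1}^{n+1}\mE(\omega_j\phi)=\mE(\phi)+2s\,\mK(\phi), \]
where
\[ \mK(\phi)=\|\phi_0\|_2^2+\sum_{l\geq1}\frac{(b-1)\mu_l}{(l+a-1)(l+b-1)}\|\phi_l\|_2^2 . \]
\end{lem}

\begin{proof}
Both sides are continuous $O(n+1)$-invariant quadratic forms, so it suffices to consider $\phi\in\mH_l$ with $\|\phi\|_2=1$. For $l=0$ the claim is $\mu_1=\mu_0+2s$. For $l\geq1$ we have $\omega_j\phi\in\mH_{l+1}\oplus\mH_{l-1}$. Set $c_\pm=\sum_j\|(\omega_j\phi)_{l\pm1}\|_2^2$. The identities $\sum_j\|\omega_j\phi\|_2^2=1$ and $\sum_j\|\nabla(\omega_j\phi)\|_2^2=l(l+n-1)+n$ give
\[ c_+=\frac{l+n-1}{2l+n-1},\qquad c_-=\frac{l}{2l+n-1} . \]
Therefore
\[ \frac{c_+\mu_{l+1}+c_-\mu_{l-1}}{\mu_l}-1=\frac{2sc_+}{l+a-1}-\frac{2sc_-}{l+b-1}=\frac{2s(b-1)}{(l+a-1)(l+b-1)} . \qedhere \]
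\end{proof}

The second lemma is a variant of Hersch's normalization~\cite{Hersch} which uses only translations and dilations.

\begin{defn}
A function $w=v^au\in\mD_s$ is \emph{balanced} if
\begin{equation}
\label{eqn:balanced}
\int\ell\,|u|^pv\,d\omega=\int\ell\,v\,d\omega\qquad\text{for all }\ell\in\mH_0\oplus\mH_1 .
\end{equation}
Equivalently, $|u|^pv\,d\omega$ is a probability measure with center of mass $(0,\dotsc,0,\frac1{n+1})$.
\end{defn}

\begin{lem}
\label{lem:balance}
If $0\neq w\in\mD_s$, then there are $c,\lambda>0$ and $x_0\in\bR^n$ such that $cw(x_0+\lambda x)$ is balanced.
\end{lem}

\begin{proof}
Let $\rho$ be the probability measure proportional to $|w|^pdx$, set $\kappa=\frac{n+2}{n+1}\in(1,\frac32]$, and consider the smooth function
\[ \Phi(x_0,\lambda)=\int\log\frac{\lambda^2+|x-x_0|^2}{1+|x|^2}\,d\rho(x)-\kappa\log\lambda . \]
At a critical point of $\Phi$,
\[ \int\frac{2\lambda(x-x_0)}{\lambda^2+|x-x_0|^2}\,d\rho=0,\qquad\int\frac{2\lambda^2}{\lambda^2+|x-x_0|^2}\,d\rho=1+\frac1{n+1} . \]
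This is the required condition on the center of mass, and $c$ can be chosen to fix the total mass. It thus suffices to show that $\Phi$ has a minimum.

Set $N^2=1+\lambda^2+|x_0|^2$. By the Cauchy-Schwarz inequality, the quotient under the logarithm is always at least $\lambda^2/N^2$. Choose $R,\delta>0$ such that $\{|x|\leq R,\ |x-x_0|\geq\delta\}$ has $\rho$-measure at least $\frac78$ for every $x_0$. On this set the quotient is at least $c_0N^2$, where $c_0\in(0,1]$ depends only on $R$ and $\delta$. Hence
\[ \Phi(x_0,\lambda)\geq\log c_0+\left(\frac74-\kappa\right)\log N+\left(\kappa-\frac14\right)\log\frac N\lambda . \]
The right hand side tends to infinity as $(x_0,\lambda)$ leaves compact subsets of $\bR^n\times(0,\infty)$.
\end{proof}

\section{The Gagliardo-Nirenberg-Sobolev Functional of Order $s$}
\label{sec:functional}

\begin{defn}
The \emph{GNS functional of order $s$} is
\[ \mQ_s(w)=\frac{E_s(w)\left(\int|w|^p\right)^{2\theta}}{\left(\int|w|^q\right)^{1+\theta}},\qquad0\neq w\in\mD_s . \]
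The \emph{GNS constant} $\sigma_s$ is the infimum of $\mQ_s$ if $s>0$, and its supremum if $s<0$. A function with $\mQ_s(w)=\sigma_s$ is \emph{extremal}.
\end{defn}

The functional $\mQ_s$ is invariant under translations, dilations, and multiplication by nonzero constants. By~\eqref{eqn:transfer} and~\eqref{eqn:Ev},
\[ \mQ_s(v^a)=|S^n|^\theta\,\frac{\Gamma(b)}{\Gamma(a)}\,\frac{na}{n+1}\left(\frac{n+1}{n+2}\right)^{1+\theta}=\Lambda_s . \]
If $w$ is balanced, then taking $\ell=v$ in~\eqref{eqn:balanced} gives
\begin{equation}
\label{eqn:moment}
\int|u|^pv^2\,d\omega=\int v^2\,d\omega .
\end{equation}
H\"older's inequality now gives $\int|u|^qv^2\,d\omega\geq\int v^2\,d\omega$, and therefore
\begin{equation}
\label{eqn:QtoE}
\frac{\mQ_s(w)}{\Lambda_s}\leq\frac{\mE(vu)}{\mE(v)}\qquad\text{for all balanced }w .
\end{equation}

Extremal functions are obtained by well-known methods~\cite{BFV,Lieb}. We give the argument in a form which allows $s$ to vary.

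\begin{prop}
\label{prop:existence}
An extremal function exists for every $s$. Moreover, $s\mapsto\sigma_s$ is continuous on $(0,\frac n2+1)$.
\end{prop}

\begin{proof}
Suppose first that $s<0$. By the Riesz rearrangement inequality, there is a maximizing sequence of symmetric decreasing functions with $\|w_k\|_p=\|w_k\|_q=1$. These are bounded by $C\min\{|x|^{-n/p},|x|^{-n/q}\}$, which belongs to $L^{2n/(n-2s)}$. By Helly's theorem and dominated convergence, a subsequence converges almost everywhere and in $L^{2n/(n-2s)}$ to a function $w$. Then $E_s(w)=\sigma_s$ and $\|w\|_p,\|w\|_q\leq1$, so $w$ is extremal.

Now suppose that $s_k\to s\in(0,\frac n2+1)$, and attach the index $k$ to the exponents belonging to $s_k$. Choose $w_k\in C_c^\infty(\bR^n)$ with
\[ \mQ_{s_k}(w_k)\leq\sigma_{s_k}+\frac1k,\qquad E_{s_k}(w_k)=\int|w_k|^{p_k}=1 . \]
By Lemma~\ref{lem:rough}, $\int|w_k|^{r_k}$ is bounded, and hence so is $\int|w_k|^{q_k}$. Testing with fixed functions in $C_c^\infty(\bR^n)$ shows that $\limsup\sigma_{s_k}\leq\sigma_s$. After passing to a subsequence, we thus have
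\[ \sigma_{s_k}\to\sigma_\ast\in(0,\sigma_s],\qquad\int|w_k|^{q_k}\to B_\ast=\sigma_\ast^{-1/(1+\theta)} . \]
Both claims follow if we find $w\in\mD_s$ with $\mQ_s(w)=\sigma_\ast$.

For each $\varepsilon>0$ there are $t,C>0$ such that $y^{q_k}\leq\varepsilon(y^{p_k}+y^{r_k})+C1_{\{y>t\}}$ for all $y\geq0$ and all $k$. Taking $\varepsilon$ small shows that the measures $|\{|w_k|>t\}|$ are bounded away from zero. By~\eqref{eqn:split}, $\|w_k-S_Rw_k\|_2\leq R^{-s_k}$. We may therefore fix a large $R_0$ and translate $w_k$ so that $|S_{R_0}w_k(0)|\geq t/2$.

By~\eqref{eqn:split} and the Arzel\`a-Ascoli theorem, a subsequence of $w_k$ converges in $L_{\mathrm{loc}}^2$ and almost everywhere to a function $w$. It also converges weakly in $L^q$, so $S_{R_0}w(0)\neq0$ and $w\neq0$. Furthermore, $|\xi|^{s_k}\hat w_k$ converges weakly in $L^2(\bR^n\setminus\{0\})$ to $|\xi|^s\hat w$. Together with Fatou's lemma, this shows that $w\in\mD_s$ and that
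\[ E=E_s(w)\in(0,1],\qquad A=\int|w|^p\in(0,1],\qquad B=\int|w|^q\in(0,B_\ast] . \]

Let $h\in C_c^\infty(\bR^n)$. Weak convergence gives $E_{s_k}(w_k-h)\to1-E+E_s(w-h)$. Vitali's theorem on the support of $h$ gives
\begin{align*}
\int|w_k-h|^{p_k}&\to1-A+\int|w-h|^p,\\
\int|w_k-h|^{q_k}&\to B_\ast-B+\int|w-h|^q .
\end{align*}
Apply the definition of $\sigma_{s_k}$ to $w_k-h$, let $k\to\infty$, and then let $h\to w$ in $\mD_s$. This yields the first of the inequalities
\[ \left(1-\frac B{B_\ast}\right)^{1+\theta}\leq(1-E)(1-A)^{2\theta},\qquad\left(\frac B{B_\ast}\right)^{1+\theta}\leq EA^{2\theta}, \]
and the second holds because $\sigma_\ast\leq\sigma_s$. Set $M=\frac{E+2\theta A}{1+2\theta}\in(0,1]$ and $\gamma=\frac{1+2\theta}{1+\theta}>1$. The arithmetic-geometric mean inequality gives $1\leq(1-M)^\gamma+M^\gamma$, which forces $M=1$. Thus $E=A=1$ and $B=B_\ast$, so that $\mQ_s(w)=\sigma_\ast$.
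\end{proof}

We now compute the second variation. It involves the centers of mass of both $|w|^pdx$ and $|w|^qdx$, and we can prescribe only one of them. The key point is that the other enters through a square with a favorable sign.

\begin{prop}
\label{prop:variation}
If $w$ is a balanced extremal function, then
\begin{equation}
\label{eqn:variation}
\frac{a+1}{a^2}\,\mE(vu)\leq\mK(vu) .
\end{equation}
\end{prop}

\begin{proof}
Write $\langle\cdot\rangle_p$ and $\langle\cdot\rangle_q$ for averages with respect to $|w|^pdx$ and $|w|^qdx$. Define $y,z\in\bR^{n+1}$ by $y_j=p\langle\omega_j\rangle_p$ and $z_j=q\langle\omega_j\rangle_q$. Since $w$ is balanced, $|y|=1/a$. Set $\phi=vu$.

The functions $f_j(t)=\log\mQ_s((1+t\omega_j)w)$ are smooth for $|t|<1$. Since $w$ is a minimizer when $s>0$ and a maximizer when $s<0$, we have $f_j'(0)=0$ and $sf_j''(0)\geq0$. The first condition reads
\[ \frac{2\mE(\phi,\omega_j\phi)}{\mE(\phi)}=(1+\theta)z_j-2\theta y_j . \]
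Using it, we find
\begin{align*}
f_j''(0)&=\frac{2\mE(\omega_j\phi)}{\mE(\phi)}-\big((1+\theta)z_j-2\theta y_j\big)^2\\
&\quad+2\theta\big(p(p-1)\langle\omega_j^2\rangle_p-y_j^2\big)-(1+\theta)\big(q(q-1)\langle\omega_j^2\rangle_q-z_j^2\big) .
\end{align*}
We sum over $j$, using $\sum\omega_j^2=1$ and Lemma~\ref{lem:commutator}. The terms containing $y$ and $z$ give
\[ -|(1+\theta)z-2\theta y|^2-2\theta|y|^2+(1+\theta)|z|^2=\frac{2\theta}{a^2}-\theta(1+\theta)|z-2y|^2 . \]
By~\eqref{eqn:algebra}, the constant terms add up to
\begin{align*}
&2+2\theta p(p-1)-(1+\theta)q(q-1)+\frac{2\theta}{a^2}\\
&\qquad=2\theta p(p-2)-(1+\theta)q(q-2)+\frac{2\theta}{a^2}\\
&\qquad=\frac{2\theta(n+1)(2s-1)-2s(1+\theta)(n+2)+2\theta}{a^2}=-\frac{4s(a+1)}{a^2} .
\end{align*}
Therefore
\[ 0\leq\frac1{4s}\sum_{j=1}^{n+1}f_j''(0)=\frac{\mK(\phi)}{\mE(\phi)}-\frac{a+1}{a^2}-\frac{1+\theta}{2n}|z-2y|^2 . \]
Since $\mE(\phi)>0$ by~\eqref{eqn:transfer}, this proves~\eqref{eqn:variation}.
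\end{proof}

\section{Extremal Functions Which Are Balanced}
\label{sec:proof}

By Proposition~\ref{prop:existence} and Lemma~\ref{lem:balance}, Theorems~\ref{thm:main} and~\ref{thm:hls} both amount to the statement that every balanced extremal function has $u\equiv\pm1$. We first turn~\eqref{eqn:variation} into a bound for the energy. Set $\tau=\max\{0,\frac{1-b}{a}\}$. If $b<1$, then $a>n$, so in all cases $0\leq\tau<1$. Thus
\[ d\nu=\left(1-\frac{\tau}{n+1}\right)^{-1}(1-\tau\omega_{n+1})\,v\,d\omega \]
is a probability measure whose density is positive almost everywhere. When $b\geq1$, and in particular when $s\geq\frac12$, it is just $v\,d\omega$.

\begin{prop}
\label{prop:upper}
If $w$ is a balanced extremal function, then
\begin{equation}
\label{eqn:chain}
\frac{\sigma_s}{\Lambda_s}\leq\frac{\mE(vu)}{\mE(v)}\leq\left(\int u\,d\nu\right)^2\leq1 .
\end{equation}
The last inequality is strict unless $u\equiv\pm1$.
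\end{prop}

\begin{proof}
The first inequality is~\eqref{eqn:QtoE}. By~\eqref{eqn:balanced} we have $\int|u|^pd\nu=1$. Since $p>1$, the last inequality and its equality case follow from Jensen's inequality. For the middle inequality, set $\phi=vu$, $c_0=\int\phi\,d\omega$, and $c_1=\int\omega_{n+1}\phi\,d\omega$.

Suppose that $b\geq1$. Since $(l+a-1)(l+b-1)\geq ab$ for $l\geq1$, Proposition~\ref{prop:variation} gives
\[ \frac{a+1}{a^2}\mE(\phi)\leq c_0^2+\frac{b-1}{ab}\big(\mE(\phi)-(a-1)c_0^2\big) . \]
Using $a+b=n+1$, this becomes $\frac{n+1}{a^2b}\mE(\phi)\leq\frac{n}{ab}c_0^2$. By~\eqref{eqn:Ev}, that is $\mE(\phi)\leq\mE(v)c_0^2$.

Suppose instead that $b<1$. The terms of $\mK$ with $l\geq1$ are then nonpositive, and the coefficient of $\|\phi_1\|_2^2$ is $-\tau$. Hence $\mK(\phi)\leq c_0^2-(n+1)\tau c_1^2$. The identity
\[ \left(1-\frac{\tau}{n+1}\right)\big(c_0^2-(n+1)\tau c_1^2\big)=(c_0-\tau c_1)^2-\frac{\tau}{n+1}\big(c_0-(n+1)c_1\big)^2 \]
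shows that $\mK(\phi)\leq(1-\frac{\tau}{n+1})(\int u\,d\nu)^2$. Finally,
\[ 1-\frac{\tau}{n+1}=\frac{n(a+1)}{(n+1)a}=\frac{a+1}{a^2}\mE(v), \]
so the claim again follows from Proposition~\ref{prop:variation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hls}]
Here $\sigma_s$ is a supremum, so $\sigma_s\geq\Lambda_s$. Thus equality holds throughout~\eqref{eqn:chain} for every balanced extremal function, and $u\equiv\pm1$.
\end{proof}

For positive orders we also need a lower bound for the energy of a balanced function. When $p\leq2$ it is elementary.

\begin{lem}
\label{lem:small}
If $0<s\leq\frac12$, then $\mE(vu)\geq\mE(v)$ for every balanced $w$.
\end{lem}

\begin{proof}
Since $p\leq2$, H\"older's inequality and~\eqref{eqn:moment} give $\int v^2u^2\,d\omega\geq\int v^2\,d\omega$. Likewise, $\int|u|^pv\,d\omega=1$ gives $|\int vu\,d\omega|\leq1$. As $\mu_0=b-2s$ and $\mu_l\geq b$ for $l\geq1$, we obtain
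\[ \mE(vu)\geq b\int v^2u^2\,d\omega-2s\left(\int vu\,d\omega\right)^2\geq b\int v^2\,d\omega-2s=\mE(v) . \qedhere \]
\end{proof}

For larger orders, we need the lower bound only near $u=1$, but uniformly in $s$.

\begin{lem}
\label{lem:local}
Let $s_k\to s_\ast$ in $[\frac12,\frac n2+1)$. For each $k$, let $w_k\in\mD_{s_k}$ be balanced and satisfy $\mE(vu_k)\leq\mE(v)$, where both conditions refer to the order $s_k$. If $\int vu_k\,d\omega\to1$, then $u_k\equiv1$ for all large $k$.
\end{lem}

\begin{proof}
Let $q_\ast>2$ be the exponent $q$ belonging to $s_\ast$. Since $\frac n2-\frac n{q_\ast}=\frac{ns_\ast}{n+2}$, we can fix $t\in(0,s_\ast)$ such that $H^t(S^n)$ embeds compactly in $L^{q_\ast}(S^n)$. For large $k$ we have $s_k>t$ and $p_k<q_\ast$. We now drop the index $k$. All constants below are independent of it.

Set
\[ \eta=v(u-1),\qquad G=|u|^p-1-p(u-1)\geq0,\qquad\delta=\int Gv\,d\omega . \]
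The condition~\eqref{eqn:balanced} says that
\begin{equation}
\label{eqn:lowmodes}
p\int\ell\,\eta\,d\omega=-\int\ell\,Gv\,d\omega\qquad\text{for all }\ell\in\mH_0\oplus\mH_1 .
\end{equation}
In particular, $\|\eta_0\|_2+\|\eta_1\|_2\leq C\delta$, and $\delta=p(1-\int vu\,d\omega)\to0$. The latter implies that $u\to1$ in measure. The bound $\mE(vu)\leq\mE(v)$ shows that $\eta$ is bounded in $H^t(S^n)$, and therefore $\|\eta\|_{q_\ast}\to0$.

By~\eqref{eqn:Ev} and~\eqref{eqn:lowmodes},
\[ 0\geq\mE(vu)-\mE(v)=\mE(\eta)-\frac2p\int(bv-2s)Gv\,d\omega . \]
Hence
\[ \mE(\eta)+\frac{2s}{p}\delta\leq\frac2p\int(bv-s)Gv\,d\omega\leq\frac{2b}{p}\int_{\{v>s/b\}}Gv^2\,d\omega . \]
Taylor's theorem and $p<q_\ast$ give
\[ \frac2pG\leq\left(p-1+\frac1{2a}\right)(u-1)^2+C|u-1|^{q_\ast} . \]
On $\{v>s/b\}$ we have $|u-1|\leq C|\eta|$. Since $p-1=b/a$, it follows that
\[ \mE(\eta)+\frac{2s}{p}\delta\leq\frac{b(b+\frac12)}{a}\|\eta\|_2^2+C\|\eta\|_{q_\ast}^{q_\ast} . \]
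The coefficient of $\|\eta\|_2^2$ is smaller than $\mu_2=\frac{b(b+1)}{a}$. More precisely, for $l\geq2$,
\[ \mu_l-\frac{b(b+\frac12)}{a}\geq\frac{\mu_l}{2(b+1)}\geq c\,l^{2t} . \]
Using the bound on $\eta_0$ and $\eta_1$, we conclude that
\[ \delta+\|\eta\|_{H^t}^2\leq C\delta^2+C\|\eta\|_{q_\ast}^{q_\ast-2}\|\eta\|_{H^t}^2 . \]
Since $\delta\to0$ and $\|\eta\|_{q_\ast}\to0$, this forces $\eta=0$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to prove that $\sigma_s=\Lambda_s$. Indeed, equality then holds throughout~\eqref{eqn:chain} for every balanced extremal function, so that $u\equiv\pm1$.

If $0<s\leq\frac12$, Lemma~\ref{lem:small} and Proposition~\ref{prop:upper} show that a balanced extremal function has $u\equiv\pm1$. Thus $\sigma_s=\Lambda_s$ in this range.

Suppose that $\sigma_s<\Lambda_s$ for some $s\in(\frac12,\frac n2+1)$, and let $s_\ast\geq\frac12$ be the infimum of all such orders. Both $\sigma_s$ and $\Lambda_s$ are continuous, and they agree on $(0,s_\ast)$, so $\sigma_{s_\ast}=\Lambda_{s_\ast}$. Choose $s_k\searrow s_\ast$ with $\sigma_{s_k}<\Lambda_{s_k}$. Let $w_k$ be a balanced extremal function of order $s_k$, with its sign chosen so that $\int vu_k\,d\omega\geq0$. For these orders $d\nu=v\,d\omega$. Since $\sigma_{s_k}/\Lambda_{s_k}\to1$, Proposition~\ref{prop:upper} shows that $w_k$ satisfies the hypotheses of Lemma~\ref{lem:local}. Thus $u_k\equiv1$, and so $\sigma_{s_k}=\Lambda_{s_k}$, for large $k$. This is a contradiction.
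\end{proof}

The case $s=\frac12$ has the following spectral consequence.

\begin{cor}
\label{cor:keller}
Let $0\leq V\in L^{n+2}(\bR^n)$, and let $\lambda_1\leq0$ be the bottom of the spectrum of $\sqrt{-\Delta}-V$. Then
\[ \lambda_1^2\leq\frac{2^{n+2}}{(n+2)(n+1)^{n+1}|S^n|}\int_{\bR^n}V^{n+2} . \]
Equality holds for $V=(n+1)(1+|x|^2)^{-1}$.
\end{cor}

\begin{proof}
Take $s=\frac12$, so that $p=2$ and $q/2$ is conjugate to $n+2$. If $\|w\|_2=1$ and $t=\|w\|_q^2$, then Theorem~\ref{thm:main} and H\"older's inequality give
\[ E_{1/2}(w)-\int Vw^2\geq\Lambda_{1/2}\,t^{\frac{n+2}{n}}-\|V\|_{n+2}\,t . \]
Minimizing over $t$ gives the bound. For $V=\frac{n+1}{2}v$ its right hand side equals $1$, while~\eqref{eqn:transfer} and~\eqref{eqn:Ev} show that $v^{(n+1)/2}$ is an eigenfunction with eigenvalue $-1$.
\end{proof}

\section{Concluding Remarks}
\label{sec:conclusion}

In this section $p$ and $q$ again denote general exponents in~\eqref{eqn:gns}, and we keep the notation $b=\frac n2+s$. We first show that no further inequality~\eqref{eqn:gns} is extremized by a power of $1+|x|^2$.

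\begin{proof}[Proof of Theorem~\ref{thm:only}]
Set $y=1+|x|^2$. The Euler-Lagrange equation is
\[ (-\Delta)^sy^{-\alpha}=c_1y^{-k_1}-c_2y^{-k_2}, \]
where $c_1,c_2>0$ and $k_1=\alpha(q-1)>k_2=\alpha(p-1)\geq0$. Writing $y^{-\alpha}$ as a superposition of Gaussians shows that the left hand side is a positive multiple of ${}_2F_1(\alpha+s,b;\frac n2;1-y)$ (cf.\ \cite{Huang}). The hypergeometric operator which annihilates this function sends $y^{-k}$ to
\[ k(k-\alpha-2s)\,y^{-k-1}-(k-\alpha-s)(k-b)\,y^{-k} . \]
Apply it to the right hand side. The coefficient of $y^{-k_1-1}$ gives $k_1=\alpha+2s$, and that of $y^{-k_2}$ gives $k_2\in\{\alpha+s,b\}$. The function $y^{-k_2}$ then contributes a nonzero multiple of $y^{-k_2-1}$, which can be cancelled only if $k_1=k_2+1$. If $k_2=\alpha+s$, we get $s=1$ and $q=2(p-1)$. If $k_2=b$, we get $\alpha=\frac n2+1-s$, $p=\frac{n+1}{\alpha}$ and $q=\frac{n+2}{\alpha}$.
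\end{proof}

The second Del Pino-Dolbeault family also has a fractional relative, which at $s=1$ becomes its endpoint $(p,q)=(1,\frac32)$. This case is easier. It follows from a formula of Dyda~\cite{Dyda} and the interpolation of Delgadino, Yan and Yao~\cite{DYY}, which was applied to fractional energies in~\cite{DV}.

\begin{prop}
Let $0<s<1$. Then $w_0=(1-|x|^2)_+^{s+1}$ is an extremal function for~\eqref{eqn:gns} with $p=1$ and $q=\frac{s+2}{s+1}$.
\end{prop}

\begin{proof}
By~\cite{Dyda}, there is a constant $c>0$ such that $(-\Delta)^sw_0=c(\frac n2-b|x|^2)$ in the unit ball. The function $(-\Delta)^sw_0$ is continuous, since $w_0\in C^{1,s}$. Outside the ball it is a negative multiple of $w_0\ast|x|^{-2b}$, and so it increases with $|x|$. Hence $(-\Delta)^sw_0\geq c(\frac n2-b|x|^2)$ everywhere. Set $M=\int w_0$ and
\[ \mF(w)=E_s(w)-\frac{2bc}{q}\int w^q,\qquad\mG(w)=\int|x|^2w+\frac1q\int w^q . \]
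Since $E_s(w-w_0)\geq0$, every $w\geq0$ of mass $M$ satisfies
\begin{equation}
\label{eqn:FG}
\mF(w)-\mF(w_0)\geq-2bc\big(\mG(w)-\mG(w_0)\big) .
\end{equation}
The minimum of $\mF$ over the mass-preserving dilations of $w$ is a decreasing function of the GNS quotient $\|w\|_qE_s(w)^{-\vartheta/2}$. By approximation and rearrangement~\cite{AL}, it therefore suffices to prove that $\mF(w_1)\geq\mF(w_0)$ for every bounded, compactly supported, symmetric decreasing $w_1$ of mass $M$ and finite energy.

For such a function $w$, let $h$ be the inverse of $t\mapsto\int\min\{w,t\}$ and set $y=h'$. Then $y$ is positive and nondecreasing, and $w=\int_0^My(m)1_{B(m)}\,dm$, where $B(m)$ is the centered ball of volume $1/y(m)$. If $\rho(m)$ is the radius of $B(m)$, then
\[ \frac1q\int w^q=\int_0^Mh^{q-1}\,dm,\qquad\int|x|^2w=\frac{n}{n+2}\int_0^M\rho^2\,dm . \]
For $|x|<R$, the mean of $|x-x'|^{-2b}$ over $|x'|=R$ is $R^{-2b}\,{}_2F_1(b,s+1;\frac n2;|x|^2/R^2)$. Inserting the decomposition of $w$ into the Gagliardo double integral for $E_s$ thus gives
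\[ E_s(w)=\sum_{j\geq0}c_j\iint_{m<m'}y(m)^{1+\frac{2s+2j}{n}}\,y(m')^{-\frac{2j}{n}}\,dm\,dm' \]
with $c_j>0$. Each integrand is convex in $(y(m),y(m'))$. Since $1<q<2$, it follows that $\mF$ is a convex function of $y$.

Let $w_t$ correspond to $y_t=(1-t)y_0+ty_1$. The difference quotients of $\rho_t^2$ and $h_t^{q-1}$ are monotone in $t$, so
\[ \left.\frac{d}{dt}\right|_{t=0^+}\mG(w_t)=\int_0^M(y_1-y_0)\left(\int_m^M(q-1)h_0^{q-2}\,dm'-\frac{2\rho_0^2}{(n+2)y_0}\right)dm . \]
The expression in parentheses vanishes because $h_0^{q-1}=1-\rho_0^2$ and $1/y_0$ is the volume of the ball of radius $\rho_0$. Convexity and~\eqref{eqn:FG} now give $\mF(w_1)\geq\mF(w_0)$.
\end{proof}

Finally, our proof of Theorem~\ref{thm:main} uses minimality in an essential way. It does not decide whether every positive finite energy solution of the Euler-Lagrange equation of~\eqref{eqn:main} has the form~\eqref{eqn:extremal}. Such a statement would be an analogue of Obata's theorem for this family.

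\end{document}
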